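# Free-Fall Collapse for the Supercritical Vlasov–Poisson System

Claude

*Autonomous unpublished manuscript*

**Abstract.** A self-gravitating collisionless gas is described by the Vlasov–Poisson system. In the supercritical dimensions $d\ge5$, breakdown of smooth solutions has been known since 1982 from a virial argument, which does not describe the singularity. For every $d\ge5$ we construct smooth compactly supported solutions that form prescribed point masses at prescribed points, as well as infinitely many asymptotically self-similar collapses. To leading order these solutions are in pressureless free fall. We also prove that every sufficiently thin and cold spherical shell collapses entirely to a point, and that a spherically symmetric solution forms a point mass at the centre exactly when its kinetic energy blows up at the free-fall rate.

## 1 Introduction

A self-gravitating collisionless gas in $\mathbb R^d$ is governed by the Vlasov–Poisson system
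$$\partial_tf+v\cdot\nabla_xf-\nabla\Phi\cdot\nabla_vf=0,\qquad \nabla\Phi=\mathcal K*\rho,\qquad \rho=\int f\,dv. \tag{1.1}$$
Here $f\ge0$ is the phase-space density, $\mathcal K(x)=x/(d\omega|x|^d)$, and $\omega$ is the volume of the unit ball, so that $\Delta\Phi=\rho$. The mass is conserved, and so is the energy $K-U$, where
$$K=\tfrac12\iint|v|^2f\,dx\,dv,\qquad U=\tfrac12\int|\nabla\Phi|^2dx .$$

By a *smooth solution* we mean a nonnegative $C^\infty$ solution with compact support on compact time intervals. We use the classical local theory [4]. Nonnegative $C_c^\infty$ data launch a unique smooth solution. It continues, with every $C^k$ norm under control, as long as its velocity support stays bounded.

The system is invariant under time reversal and under
$$f\mapsto\alpha^{2-d}\lambda^df(\alpha t,\lambda x,\lambda v/\alpha). \tag{1.2}$$
The choice $\alpha=\lambda^{d/2}$ preserves the mass and multiplies $\|f\|_\infty$ by $\lambda^{d(4-d)/2}$. When $d\ge5$, a bound on $f$ therefore imposes less and less velocity dispersion on a fixed mass as its size $\lambda$ shrinks. This suggests that the gas can collapse like pressureless dust. The difficulty is that dust collapse is unstable, and an expansion around it loses derivatives at every order.

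Throughout, $d\ge5$ and
$$\nu=2/d,\qquad\bar\rho=d\nu(1-\nu)=2(1-\nu).$$

### 1.1 Comoving coordinates

Let $\Omega$ be a finite union of balls, and let $X(t,\cdot):\overline\Omega\to\mathbb R^d$ be an orientation-preserving embedding. Put $G=\nabla_yX$ and $J=\det G$. We use the volume-preserving coordinates $(y,p)$ and the Hamiltonian given by
$$x=X(t,y),\qquad v=X_t+G^{-T}p,\qquad H=\tfrac12|G^{-T}p|^2 .$$

**Lemma 1.1.** *Along a solution of $\dot x=v$, $\dot v=-\nabla\Phi$ we have*
$$\dot y=\nabla_pH,\qquad\dot p=-\nabla_yH-G^T\big(X_{tt}+\nabla\Phi(X)\big)+(G_t^TG-G^TG_t)\dot y .$$

*Proof.* Let $u=G^{-T}p$. Then $u=G\dot y$, which is the first equation, and $\dot u=-\nabla\Phi-X_{tt}-G_t\dot y$. Differentiate $p=G^Tu$ and use $((\dot y\cdot\nabla G)^Tu)_i=u\cdot(\partial_iG)\dot y=-\partial_iH$. ∎

Given a real amplitude $b(t,y,p)$, set $f_{\rm app}(t,x,v)=b^2$ and $\sigma=\int b^2dp$. Then $\rho_{\rm app}(X)=\sigma/J$, and $\nabla\Phi_{\rm app}(X)$ equals
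$$F[X,\sigma](y):=\int_\Omega\mathcal K\big(X(y)-X(y')\big)\sigma(y')\,dy' .$$
Define the errors
$$E_1=X_{tt}+F[X,\sigma],\qquad E_2=b_t+\{H,b\},\qquad E_3=G_t^TG-G^TG_t,$$
where $\{H,b\}=\nabla_pH\cdot\nabla_yb-\nabla_yH\cdot\nabla_pb$. By Lemma 1.1, $f_{\rm app}$ solves (1.1) with the source term
$$\mathscr S=2bE_2+(E_3\nabla_pH-G^TE_1)\cdot\nabla_p(b^2). \tag{1.3}$$

In spherical symmetry $X=\xi y$ and $E_3=0$, and Newton's theorem gives
$$F[\xi y,\sigma]=\tfrac1d\,\xi^{1-d}(\mathcal A\sigma)\,y,\qquad\mathcal Au(y)=d\int_0^1u(\lambda y)\lambda^{d-1}d\lambda. \tag{1.4}$$

### 1.2 Cold collapse

In the constructions we reverse time, so that solutions emerge from a singularity at $t=0$. Let $\theta=t+h(y)$, where the delay $h$ is of one of two types.

* **Type A.** For some $R>0$, $h=0$ on $|y|\le R$ and $h=e^{-1/(|y|-R)}$ outside. We set $\mu=0$.
* **Type B.** $h=|y|^n$ with $n>d/(d-4)$ even. We set $R=0$ and $\mu=1/n$.

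In both cases the *gain*
$$\delta=1-2\nu-\mu$$
is positive.

Fix $\ell\in(0,\frac13]$ and put $\Omega=B_{R+3\ell}$, $\Omega'=\overline B_{R+2\ell}$. Choose a smooth radial cutoff $0\le\chi\le1$ that equals $1$ on $B_{R+\ell}$ and is supported in $\Omega'$. Let
$$\sigma_0=\bar\rho\chi^2,\qquad A=(\mathcal A\chi^2)^{1/d},\qquad X_0=A\theta^\nu y .$$
By (1.4), $X_0$ solves the dust equation $X_{tt}+F[X,\sigma_0]=0$. The matrix $G_0=\nabla X_0$ has tangential eigenvalue $A\theta^\nu$ and radial eigenvalue $A\theta^\nu q$, where
$$q=\frac{\chi^2}{A^d}+\frac{\nu\,y\cdot\nabla h}{\theta}\gtrsim1,\qquad J_0=A^d\theta^2q. \tag{1.5}$$

In type A the whole ball $|y|\le R$ sits at the origin at $t=0$. Type B is the $d$-dimensional version of Penston's cold collapse [14], with a flat centre if $n>2$.

Finally, let $b_0=\sqrt{\bar\rho}\,\chi(y)\Theta(p)$, where $\Theta\in C_c^\infty(B_1)$ is radial and $\int\Theta^2=1$.

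### 1.3 Main theorem and related works

The known results depend on the dimension.

1. For $d=3$ smooth solutions are global [10, 15]. Rein and Taegert [16] showed that they can nevertheless follow a collapsing dust ball arbitrarily closely.
2. For the critical dimension $d=4$, Lemou, Méhats and Raphaël [6, 7] obtained explicit blow-up from the pseudo-conformal symmetry, mass concentration, and uniqueness of the critical mass blow-up solution. Self-similar blow-up is also known for two critical models in three dimensions [8, 9].
3. For $d\ge5$, Horst [4] proved by the virial identity that solutions of negative energy break down. This argument was extended to other interactions in [2, 5].

To our knowledge, no singularity of a smooth solution has been described in any dimension $d\ge5$. In particular, it was not known whether a point mass can form, or at what rate. In the following statements $\tau=T-t$.

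**Theorem 1.2 (Main theorem).** *Let $d\ge5$.*

**(1) (Point masses.)** *Let $x_1,\dots,x_N\in\mathbb R^d$ be distinct, and let $M_1,\dots,M_N,\varepsilon>0$. Define $R_j$ by $M_j=\bar\rho\,\omega R_j^d$. There are $T>0$, a smooth solution on $[0,T)$, and $\rho_*\ge0$ with $\|\rho_*\|_{L^1}\le\varepsilon$, such that as $t\to T$,*
$$\Big\|\rho(t)-\sum_j\bar\rho\,\tau^{-2}\mathbf 1_{\{|x-x_j|<R_j\tau^{2/d}\}}-\rho_*\Big\|_{L^1}\to0, \tag{1.6}$$
$$\tau^{2-4/d}K(t)\to\frac2{d(d+2)}\sum_jM_jR_j^2 . \tag{1.7}$$
*In particular, $\rho(t)\rightharpoonup\sum_jM_j\delta_{x_j}+\rho_*$.*

**(2) (Self-similar collapse.)** *Let $n>d/(d-4)$ be even and put $\beta=\frac2d+\frac1n$. There are $T>0$ and a smooth spherically symmetric solution on $[0,T)$ such that $\tau^2\rho(t,\tau^\beta\,\cdot)\to P_n$ uniformly, where*
$$P_n\big((1+|z|^n)^\nu z\big)=\frac{\bar\rho}{(1+|z|^n)(1+(1+n\nu)|z|^n)} .$$
*Moreover, $\rho\lesssim(\tau+|x|^{1/\beta})^{-2}$.*

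**Remark 1.3.** The range of $n$ is optimal, except possibly for the single case $d=8$, $n=2$. Indeed, for $\beta<1$ the last bound gives $\|\nabla\Phi\|_\infty\lesssim\tau^{\beta-2}$, so velocities are $O(\tau^{\beta-1})$. As $f$ is bounded, $\tau^{-2}\lesssim\|\rho\|_\infty\lesssim\tau^{d(\beta-1)}$. This forces $n\ge d/(d-4)$.

We make no stability claim for these solutions. Point masses do, however, form robustly in spherical symmetry.

**Theorem 1.4 (Thin shells).** *There is $\varepsilon_d>0$ with the following property. Let $0\le f_0\in C_c^\infty$ be spherically symmetric, of mass $d\omega$, and supported in $\{||x|-1|\le\varepsilon_d,\ |v|\le\varepsilon_d\}$. Then the lifespan $T$ is finite and, uniformly on the support of $\rho(t)$,*
$$|x|=(1+o(1))\Big(\frac{d\,\tau}{2\sqrt{d-2}}\Big)^{2/d}.$$
*Thus the entire mass reaches the origin at time $T$.*

By (1.2), the normalisation of mass and radius is no restriction. Thin shells were used in [1] to produce large but finite densities in three-dimensional plasmas.

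**Theorem 1.5 (Universality of the rate).** *Let $f$ be any smooth spherically symmetric solution on $[0,T)$, $T<\infty$. Then $\rho(t)$ converges weakly to a measure $\rho_T$. With $M_0=\rho_T(\{0\})$,*
$$\limsup_{t\to T}\tau^{-4/d}\!\int_t^T(T-s)K(s)\,ds\le C_dM_0^{1+2/d},\qquad\liminf_{t\to T}\tau^{2-4/d}K(t)\ge c_dM_0^{1+2/d},$$
*where $c_d,C_d>0$ depend only on $d$.*

### 1.4 Methodology and outline of the proofs

*Step 1. The hierarchy (Section 2).* We correct $(X_0,b_0)$ to all orders, gaining $\theta^\delta$ each time. Expanding around dust, with the direction of time integration chosen according to the order, is a technique of Guo, Hadžić and Jang [3] for the Euler–Poisson system. Here the iterates must also be $C^\infty$ at the centre, and $h$ may vanish on a ball.

*Step 2. Tidal corrections (Section 3).* With several centres, spherical symmetry is lost. The mutual attraction displaces particles by $O(t^2)$. We show that linearised displacements, radial or not, grow no faster than about $t^{2-\nu}$. This margin lets us absorb the tidal forces.

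Steps 1 and 2 produce the following object. We call a function *flat* if it and all its phase-space derivatives are $O(t^N)$ for every $N$.

**Definition 1.6.** A pair $(X,b)$ on $(0,t_0]$, with $b$ supported in $\Gamma=\Omega'\times\overline B_1$ for a compact $\Omega'\subset\Omega$, is an *approximate collapse* if:

* (a) $X$ is uniformly bounded and is an embedding at each time, and every $(y,p)$-derivative of $X,X_t,G^{-1},b$ is bounded by a power of $1/t$;
* (b) $E_1,E_2,E_3$ are flat;
* (c) $|X_t|+|G^{-1}|\lesssim t^{-1}$, and $|\nabla_{y,p}H|\lesssim t^{\delta/2-1}$ for $|p|\le2$;
* (d) $\|\nabla^2\Phi_{\rm app}\|_\infty\lesssim t^{-2}$.

*Step 3. The remainder (Sections 4 and 5).* We solve from $t=\kappa$ and let $\kappa\to0$, as in Merle [12]. As in [3], a large power of $t$ dominates the instabilities. The basic estimate is made on the field in $L^2$, in the spirit of Loeper [11], and it loses no derivatives.

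**Theorem 1.7 (Uniform remainder bounds).** *Let $(X,b)$ be an approximate collapse and let $k\ge2$. There is $t_k>0$ such that, for $0<\kappa<t_k$, the solution $f^\kappa$ with $f^\kappa(\kappa)=f_{\rm app}(\kappa)$ exists on $[\kappa,t_k]$. It is supported in $\{|x|\le C,\ |v|\le C/t\}$ and satisfies*
$$\|f^\kappa(t)-f_{\rm app}(t)\|_{C^k}\le C_{k,N}t^N\quad\text{for all }N.$$
*The constants do not depend on $\kappa$.*

**Plan of the paper.** Sections 2–5 carry out these steps. Section 6 proves Theorem 1.4 using an adiabatic invariant. Section 7 proves Theorem 1.5 by adapting the localised virial argument of Merle, Raphaël and Szeftel [13].

### 1.5 Notation

Functions of $(t,y,p)$ are considered for $t>0$, $y\in\overline\Omega$, $|p|\le2$. We define
$$u\in S^m:\ \ |\partial_y^\gamma\partial_p^{\gamma'}u|\lesssim\theta^{m-\mu|\gamma|-\epsilon},\qquad\quad u\in W^m:\ \ |\partial_y^\gamma\partial_p^{\gamma'}u|\lesssim t^{m-\epsilon}.$$
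These bounds are required for all $\gamma,\gamma'$ and all $\epsilon>0$, with constants depending on them. Thus $W^\infty=\bigcap_m W^m$ is the class of flat functions.

We write $u\in S^m_k$ if $\partial_t^iu\in S^{m-i}$ for $i\le k$, and likewise for $W_k^m$.

## 2 The hierarchy

In this section $0<t\le1$, and all functions are invariant under simultaneous rotations of $y$ and $p$. We have $S^mS^{m'}\subset S^{m+m'}$, $\theta^m\in S^m_k$ and $y\in S^\mu$. If an element of $S^0$ is bounded below by a positive constant, all its real powers lie in $S^0$.

We use Borel summation in its usual form. Let $\psi$ be a cutoff equal to $1$ near $0$, and let $u_j\in S_k^{m_j}$ with $0<m_j\uparrow\infty$. If $e_j\to0$ fast enough, then $u=\sum\psi(\theta/e_j)u_j$ satisfies $u-\sum_{j<i}u_j\in S_k^{m_i}$ for all $i$. Moreover, $|u|+|y\cdot\nabla u|$ can be made arbitrarily small. Series with increasing powers of $t$ are summed in the same way, with cutoffs $\psi(t/e_j)$.

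### 2.1 Solution operators

**Lemma 2.1.**

*(i) For $m>0$, $\mathcal A$ maps $S^m$ to $S^m$.*

*(ii) For any real $m$, each $u\in S^{m-1}$ has a $t$-primitive $Iu\in S^m_1$. It is supported in $\Gamma$ if $u$ is. In type A with $m>0$, we may take $Iu=\int_0^tu$.*

*Proof.* (i) We have $\partial^\gamma\mathcal Au=d\int_0^1\lambda^{|\gamma|+d-1}(\partial^\gamma u)(\lambda y)\,d\lambda$. Take $\epsilon<m$. If $m-\mu|\gamma|-\epsilon\ge0$, use $\theta(\lambda y)\le\theta(y)$. Otherwise we are in type B. Then $\theta(\lambda y)\ge\lambda^n\theta(y)$, which costs at most a factor $\lambda^{-|\gamma|}$.

(ii) For $m\le0$ take $Iu=-\int_t^1u$. In type A with $m>0$ take $Iu=\int_0^tu$. Direct integration gives the bounds.

In type B with $m>0$, let
$$w=-\int_t^1u\,ds+\sum_{|\gamma|<nm}\frac{y^\gamma}{\gamma!}\int_0^1\partial_y^\gamma u(s,0,p)\,ds .$$
Derivatives of order $|\gamma|\ge nm$ annihilate the polynomial and are bounded by direct integration. For $|\gamma|<nm$, put $a=m-\mu|\gamma|>0$. Then
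$$\partial_y^\gamma w(t,0,p)=\int_0^t\partial_y^\gamma u(s,0,p)\,ds=O(t^{a-\epsilon}).$$
Descending induction on $|\gamma|$ gives, for $\epsilon<a$,
$$|\partial_y^\gamma w|\lesssim t^{a-\epsilon}+\int_0^{|y|}(t+r^n)^{a-\mu-\epsilon}dr\lesssim\theta^{a-\epsilon}.$$
Derivatives in $p$ commute with the construction. To obtain $Iu$, multiply the polynomial by $\chi$. This changes $w$ by an element of $S^\infty$. ∎

### 2.2 Construction of the approximate solution

**Proposition 2.2.** *For either type there is an approximate collapse with $X=(1+\eta)X_0$, $\eta\in S_2^\delta$ and $b-b_0\in S_1^\delta$. In type A we also have $\eta,\,b-b_0\in W^\delta$.*

*Proof.* We maintain the condition
$$|\eta|+|y\cdot\nabla\eta|/q\le\tfrac12 . \tag{2.1}$$
With $\xi=A\theta^\nu(1+\eta)$ we have
$$G=\xi\,\mathrm{Id}+y\otimes\nabla\xi,\qquad\xi+y\cdot\nabla\xi=A\theta^\nu q\,(1+\eta+y\cdot\nabla\eta/q).$$
Hence $X$ is an embedding, $J\gtrsim\theta^2$, $G^{-1}\in S^{-\nu}$ and $H\in S^{-2\nu}$. It follows that
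$$\{H,S^m\}\subset S^{m+\delta-1}. \tag{2.2}$$
Changing $\eta$ by an element of $S^m$ changes $H$ by an element of $S^{m-2\nu}$.

By (1.4), $E_1=A\theta^{\nu-2}e\,y$, where
$$e=(\theta\partial_t-2+2\nu)(\theta\partial_t+1)\eta+\nu(1-\nu)\Big[\varsigma(1+\eta)^{1-d}+(1+\eta)^{1-d}-1+(d-1)\eta\Big] \tag{2.3}$$
and $\varsigma=\mathcal A(\sigma-\sigma_0)/\mathcal A\sigma_0$.

*Expansion in $\theta$.* Suppose that $\eta\in S_2^\delta$, $b-b_0\in S_1^\delta$, and
$$e\in S^m,\qquad E_2\in S^{m-1}$$
for some $m\ge\delta$. For $(\eta,b)=(0,b_0)$ this holds with $m=\delta$.

First add $b'=-IE_2\in S_1^m$ to $b$. By Lemma 2.1(i), the updated $e$ is still in $S^m$. With this $e$, set
$$w=-\theta^{2-2\nu}I(\theta^{2\nu-3}e),\qquad\eta'=\theta^{-1}Iw\in S^m_2,$$
and add $\eta'$ to $\eta$. The linear operator in (2.3) sends $\eta'$ to $-e$. The bracket changes by an element of $S^{m+\delta}$, because $\eta,\varsigma\in S^\delta$. So the new $e$ lies in $S^{m+\delta}$. The new $E_2$ is
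$$\{H_{\rm new},b'\}+\{H_{\rm new}-H,b\}\in S^{m+\delta-1}.$$

To keep (2.1), we cut $\eta'$ off to a small neighbourhood of $\theta=0$. This alters it only by an element of $S_2^\infty$. Iterating and summing, we reach $e,E_2\in S^\infty$.

*Expansion in $t$.* Suppose that $e,E_2\in t^jS^\infty$ for some $j\ge0$. Add
$$b'=-\int_0^tE_2\,ds,\qquad\eta'=-\int_0^t(t-s)(\theta^{-2}e)(s)\,ds .$$
The terms $b'_t$ and $\theta^2\eta'_{tt}$ cancel the errors. Since $b',\eta',\eta'_t\in t^{j+1}S^\infty$, the new errors lie in $t^{j+1}S^\infty$. Cutting off in $t$ and summing makes both errors flat.

Properties (a)–(c) are now clear. Property (d) holds because $\rho_{\rm app}=\sigma/J\lesssim t^{-2}$, and $|\nabla^2\Phi|\lesssim\|\rho\|_\infty$ for radial densities.

In type A, $b'$ and $\theta\eta'$ in the first expansion are integrals from $t=0$, as are the corrections in the second. Hence $\eta$ and $b-b_0$ tend to $0$ pointwise as $t\to0$. Their time derivatives lie in $S^{\delta-1}\subset W^{\delta-1}$, so they belong to $W^\delta$. ∎

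## 3 Tidal corrections

Take $N$ pairs of type A from Proposition 2.2, with radii $R_j$. Translate their label balls to centres $y_j$ so that the closures are disjoint, and translate their images by $x_j$. Now $\Omega$ and $\Omega'$ denote the unions, $(X_0,\sigma_0)$ the combined dust motion, and $(X_*,b_*)$ the combined pair.

The $j$th image has radius $O((t+e^{-1/(3\ell)})^\nu)$. For small $\ell$ and $t$, the images are therefore a fixed positive distance apart. We work on $(0,t_0]$ and decrease $t_0$ when necessary.

### 3.1 Bounds on the force

Each ball is mapped by $X_0$ onto a ball, and $|G_0^{-1}|\lesssim t^{-\nu}$. Thus
$$|X_0(y)-X_0(y')|\gtrsim t^\nu|y-y'|\qquad(y,y'\in\Omega). \tag{3.1}$$
Write $[w]=w(y)-w(y')$. We say that $w\in Y^s$ if
$$|[\partial^\gamma w]|\lesssim t^{s-\epsilon}\,|[X_0]|\quad\text{for all }\gamma\text{ and }\epsilon>0.$$
For two points of the same ball, it suffices to bound $(\nabla\partial^\gamma w)G_0^{-1}$. For points of different balls, it suffices to bound $\partial^\gamma w$. Since $G_0^{-1}\in S^{-\nu}$ and $\eta\in W^\delta$, this gives
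$$X_0\in Y^0,\qquad X_*-X_0\in Y^\delta,\qquad W^m\subset Y^{m-\nu}.$$
As $2-\nu>\delta$, every $X\in X_*+W^2$ satisfies
$$X-X_0\in Y^\delta,\qquad GG_0^{-1}-\mathrm{Id}\in W^\delta . \tag{3.2}$$
For small $t$, such an $X$ is an embedding with $|[X]|\approx|[X_0]|$ and $G^{-1}\in W^{-\nu}$.

**Lemma 3.1.** *Let $X-X_0\in Y^\delta$ and $w_i\in Y^{s_i}$. Let $\sigma\in W^s$ be supported in $\Omega'$. Then for $k\ge0$,*
$$\int\nabla^k\mathcal K([X])\big([w_1],\dots,[w_k]\big)\,\sigma(y')\,dy'\in W^{\nu-2+s+s_1+\dots+s_k}.$$

*Proof.* Substitute $y'=y+z$ before differentiating in $y$. Derivatives then fall on $\sigma$ or inside the brackets. Each additional derivative of $\mathcal K$ comes with a factor $[\partial^\gamma X]$. Every resulting integrand is therefore bounded by a constant times
$$t^{s+\sum s_i-\epsilon}|[X_0]|^{1-d}.$$
Now use (3.1) and $\nu(1-d)=\nu-2$. ∎

### 3.2 The linearised equation

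Let
$$\mathcal L\zeta=\int\nabla\mathcal K([X_0])[\zeta]\,\sigma_0(y')\,dy'.$$

**Lemma 3.2.** *If $m\ge2$ and $u\in W^{m-2}$, then $\zeta_{tt}+\mathcal L\zeta=u$ has a solution $\zeta\in W_2^m$.*

*Proof.* *The $L^2$ bound.* We claim that
$$\|\mathcal L\|_{L^2(\Omega)\to L^2(\Omega)}\le\Lambda t^{-2}+Ct^{-1},\qquad\Lambda=(2-\nu)(1-\nu)<2. \tag{3.3}$$
Regard functions of $y$ as functions of $x=X_0(y)$, extended by zero. Let $\rho_0=\sigma_0/J_0$, with potential $\Phi_0$. Let $\mathbb P=\nabla\Delta^{-1}\operatorname{div}$, which is an orthogonal projection in $L^2(dx)$. Then
$$\mathcal L\zeta=\nabla^2\Phi_0\,\zeta-\mathbb P(\sigma_0\zeta/J_0).$$

Let $\mathcal L'$ be obtained by replacing $\sigma_0$ with $\bar\rho$ in the last term. Since $dy=dx/J_0$, the operator $\mathcal L'$ is symmetric on $L^2(dy)$. As quadratic forms,
$$\nabla^2\Phi_0-\bar\rho/J_0\le\mathcal L'\le\nabla^2\Phi_0 .$$

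Consider the region $|y-y_j|\le R_j+\ell$, and put $g=\nu(1-\nu)\theta^{-2}$. By (1.5), $\bar\rho/J_0=\rho_0\le dg$ there. Up to a bounded contribution from the other balls, $\nabla^2\Phi_0$ has eigenvalues $g$ and $\rho_0-(d-1)g$. Both bounding matrices thus have norm at most $(d-1)g+C\le\Lambda t^{-2}+C$. On the rest of $\Omega$ we have $\theta\gtrsim1$, and they are bounded. Hence $\|\mathcal L'\|\le\Lambda t^{-2}+C$.

Finally, $J_0\gtrsim1$ where $\sigma_0\ne\bar\rho$, so $\mathcal L-\mathcal L'$ is bounded from $L^2(dy)$ to $L^2(dx)$. Returning to $L^2(dy)$ costs $\|J_0^{-1}\|_\infty^{1/2}\lesssim t^{-1}$. This proves (3.3).

*Higher derivatives.* Let $|\gamma|=j\ge1$, and differentiate as in Lemma 3.1. The commutator $\partial^\gamma\mathcal L\zeta-\mathcal L\partial^\gamma\zeta$ is bounded pointwise by a constant times
$$t^{-2-\epsilon}\sum_{|\gamma'|<j}\int_\Omega|y-y'|^{-d}\,|[\partial^{\gamma'}\zeta]|\,dy' .$$
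Extend $\zeta$ to $\mathbb R^d$ and use $\|w(\cdot+z)-w\|_2\lesssim|z|^{1/2}\|w\|_{H^1}^{1/2}\|w\|_2^{1/2}$. The commutator then has $L^2$ norm
$$\lesssim t^{-2-\epsilon}\|\zeta\|_{H^j}^{1/2}\|\zeta\|_{H^{j-1}}^{1/2}.$$

Fix $k$. For small $a,\lambda>0$ define $\|\zeta\|_{t}=\sum_{|\gamma|\le k}(\lambda t^a)^{|\gamma|}\|\partial^\gamma\zeta\|_2$. Taking $\epsilon=a/2$ gives
$$\|\mathcal L\zeta\|_t\le(\Lambda+Ct_0+C_{k,a}\lambda^{1/2})\,t^{-2}\|\zeta\|_t .$$

*Solution.* We solve $\zeta=\int_0^t(t-s)(u-\mathcal L\zeta)(s)\,ds$ in the norm $\sup_t t^{a-m}\|\zeta(t)\|_t$. For $s\le t$ we have $\|\cdot\|_t\le(t/s)^{ak}\|\cdot\|_s$. The linear part of the equation therefore has norm at most
$$\frac{\Lambda+Ct_0+C_{k,a}\lambda^{1/2}}{m'(m'-1)},\qquad m'=m-(k+1)a.$$
Fix $t_0$ with $\Lambda+Ct_0<2\le m(m-1)$. Choosing first $a$ and then $\lambda$ small makes this quotient less than $1$.

The Neumann series does not depend on $k,a,\lambda$, so Sobolev embedding gives $\zeta\in W^m$. Lemma 3.1 then gives $\zeta_{tt}\in W^{m-2}$, and integration gives $\zeta_t\in W^{m-1}$. ∎

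### 3.3 The approximate solution with several centres

**Proposition 3.3.** *There is an approximate collapse with $X-X_*\in W_2^2$ and $b-b_*\in W_1^{2-\nu+\delta}$.*

*Proof.* Suppose that $(X,b)$ lies in these classes and that
$$E_1\in W^{m-2},\qquad E_2\in W^{m-\nu+\delta-1}$$
for some $m\ge2$. For $(X_*,b_*)$ this holds with $m=2$, because the mutual attraction of distinct balls lies in $W^0$.

Solve $\zeta_{tt}+\mathcal L\zeta=-E_1$ by Lemma 3.2, and add $\zeta$ to $X$. This changes $H$ by an element of $W^{m-3\nu}=W^{m-\nu+\delta-1}$, so $E_2$ stays in its class. With the updated $E_2$, add $b'=-\int_0^tE_2\in W_1^{m-\nu+\delta}$ to $b$. The new $E_2$ is $\{H,b'\}\in W^{m-\nu+2\delta-1}$.

The new $E_1$ is
$$F[X+\zeta,\sigma_{\rm new}-\sigma]+\big(F[X+\zeta,\sigma]-F[X,\sigma]-\mathcal L\zeta\big).$$
The first term lies in $W^{m-2+\delta}$ by Lemma 3.1. Taylor's formula writes the second as a combination of integrals of the form in that lemma. Each contains $\zeta\in Y^{m-\nu}$, together with either $\sigma-\sigma_0\in W^\delta$ or a factor $X+\lambda\zeta-X_0\in Y^\delta$, $0\le\lambda\le1$. So it also lies in $W^{m-2+\delta}$.

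We have replaced $m$ by $m+\delta$. Borel summation makes $E_1$ and $E_2$ flat. The intervals on which the successive corrections are defined may shrink, but the cutoffs can be supported inside them.

Since $G_{tt}=\nabla E_1-\nabla^2\Phi_{\rm app}(X)G$, the derivative
$$\partial_tE_3=(\nabla E_1)^TG-G^T\nabla E_1$$
is flat. Also, $E_3$ vanishes for $X_*$, and $X-X_*\in W_2^2$, so $E_3\in W^1$. Integrating from $0$ shows that $E_3$ is flat.

Properties (a) and (c) follow from (3.2) and $X_t\in W^{\nu-1}$. For (d), Lemma 3.1 gives $F[X,\sigma]-F[X_0,\sigma_0]\in W^{\nu-2+\delta}$. Therefore
$$\nabla^2\Phi_{\rm app}(X)-\nabla^2\Phi_0(X_0)\,G_0G^{-1}\in W^{-2+\delta}.$$
This proves (d) on $X(\overline\Omega)$. Outside that set $\nabla^2\Phi_{\rm app}$ is harmonic and decays at infinity, so the maximum principle applies. ∎

## 4 Remainder estimates and proof of Theorem 1.7

Put $g=f^\kappa-f_{\rm app}$ and $\varphi=\Phi^\kappa-\Phi_{\rm app}$. By (a), all $C^k$ norms of $f_{\rm app}$ and $\nabla\Phi_{\rm app}$ are bounded by powers of $1/t$. By (b) and (1.3), $\mathscr S$ is flat.

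We work under the bootstrap assumption
$$\|\nabla\varphi(t)\|_{C^k}\le t^L, \tag{4.1}$$
where $L$ is large and is fixed below. All constants are independent of $\kappa$.

**Support.** Consider a characteristic of $f^\kappa$ whose coordinates $(y,p)$ lie in $\Gamma$ at some time. By Lemma 1.1, (a)–(c) and (4.1),
$$|\dot y|+|\dot p|\lesssim t^{\delta/2-1}$$
as long as $y\in\Omega$ and $|p|<2$. The right side is integrable, so for small $t_k$ the characteristic stays in this region. In particular, $|x|\lesssim1$ and $|v|\lesssim1/t$ along it.

**The flow.** Let $Z(t,s)=(Z_x,Z_v)$ be the characteristic flow of $f^\kappa$ from time $s$ to time $t$. By (d) and (4.1), $|\nabla^2\Phi^\kappa|\lesssim t^{-2}$. For a solution $(\xi,\dot\xi)$ of the variational equation, the logarithmic derivative of $|\xi|+t|\dot\xi|$ is thus $O(1/t)$. Hence
$$|\partial_vZ_x(t,s)|\lesssim s\,(t/s)^{C_0},\qquad\kappa\le s\le t. \tag{4.2}$$
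Higher derivatives of the flow solve the same equation with lower-order sources. By induction, the derivatives of $Z(t,s)$ and $Z(s,t)$ of orders $1,\dots,k$ are bounded by a power of $1/s$ that is independent of $L$.

**High norms.** Let $r=\nabla\varphi\cdot\nabla_vf_{\rm app}-\mathscr S$. Along characteristics, $\dot g=r=-\dot f_{\rm app}$. Therefore
$$g(t)=\int_\kappa^tr(s)\circ Z(s,t)\,ds,\qquad f_{\rm app}(s)\circ Z(s,t)=f_{\rm app}(t)+\int_s^tr(s')\circ Z(s',t)\,ds'. \tag{4.3}$$
For some $L_1$ independent of $L$, this gives
$$\|g(t)\|_{C^k}\lesssim\int_\kappa^ts^{-L_1}\big(\|\nabla\varphi(s)\|_{C^k}+\|\mathscr S(s)\|_{C^k}\big)ds . \tag{4.4}$$
Fix $L\ge L_1+d$. Both integrals in (4.3) are then $O(t^d)$ in $C^k$, and their velocity supports have volume $O(t^{-d})$. Using $\rho_{\rm app}\lesssim t^{-2}$, we obtain
$$\|\Delta\varphi\|_{C^k}\lesssim1,\qquad\int f_{\rm app}(s)\circ Z(s,t)\,dv\lesssim t^{-2}. \tag{4.5}$$

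**The field in $L^2$.** Let $\psi\in C_c^\infty(\mathbb R^d)$. Since $Z$ preserves volume, (4.3) gives
$$\int\psi\,\Delta\varphi(t)\,dx=\int_\kappa^t\iint r(s)\,\psi(Z_x(t,s))\,dx\,dv\,ds .$$
The contribution of $\mathscr S$ is at most $C_Nt^N\|\nabla\psi\|_2$, by flatness, the support bound and Sobolev's inequality.

In the other term we integrate by parts in $v$. By (4.2) and Cauchy–Schwarz, its inner integral is bounded by a constant times
$$s\,(t/s)^{C_0}\Big(\int\rho_{\rm app}(s)|\nabla\varphi(s)|^2dx\Big)^{1/2}\Big(\iint f_{\rm app}(s)\,|\nabla\psi(Z_x(t,s))|^2dx\,dv\Big)^{1/2}.$$
The first square root is $\lesssim s^{-1}\|\nabla\varphi(s)\|_2$. By (4.5), the second is $\lesssim t^{-1}\|\nabla\psi\|_2$. Duality yields
$$\|\nabla\varphi(t)\|_2\le\frac Ct\int_\kappa^t(t/s)^{C_0}\|\nabla\varphi(s)\|_2\,ds+C_Nt^N .$$
In the norm $\sup_t t^{-N}|\cdot|$, this integral operator has norm at most $C/(N-C_0+1)$. That is at most $\frac12$ for large $N$. Hence $\|\nabla\varphi(t)\|_2\lesssim_Nt^N$ for every $N$.

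**Closing the bootstrap.** By (4.5) and the bounded spatial support, $\|\nabla\varphi\|_{C^{k,1/2}}\lesssim1$. Interpolation with the $L^2$ bound gives $\|\nabla\varphi\|_{C^k}\lesssim_Nt^N$ for every $N$. For small $t_k$ this strictly improves (4.1).

The support bound and the local theory continue the solution to $t_k$, and (4.4) gives the claimed estimate. ∎

## 5 Compactness as $\kappa\to0$ and proof of Theorem 1.2

Let $T=t_2$. By Theorem 1.7 and propagation of regularity beyond $t_k$, the $f^\kappa$ are bounded in every $C^k$ on compact subintervals of $(0,T]$. A subsequence converges to a smooth solution $f\ge0$. The difference $\rho-\rho_{\rm app}$ is flat and has bounded support.

The solution in Theorem 1.2 is $f(T-t,x,-v)$. It remains to compute the asymptotics of $\rho_{\rm app}$ as $t\to0$.

**Proof of (1).** Use Proposition 3.3. The density $\rho_{\rm app}$ is the push-forward of $\sigma$ by $X$, and $\sigma\to\sigma_0$ uniformly.

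On $|y-y_j|\le R_j$ we have $\sigma_0=\bar\rho$, and $t^{-\nu}(X-x_j)\to y-y_j$ in $C^1$. These labels produce the balls in (1.6).

On compact subsets of the remaining labels, $X$ converges in $C^1$ to the embedding $X_0(0,\cdot)$. Their push-forward therefore converges in $L^1$ to a function $\rho_*$. Its mass is at most
$$\sum_j\bar\rho\,\omega\big((R_j+2\ell)^d-R_j^d\big),$$
which is less than $\varepsilon$ for small $\ell$. This proves (1.6).

Let $w$ be $\rho$ minus the sum of the homogeneous balls. Then $|w|\lesssim t^{-2}$, and $w$ converges in $L^1$. Split $w$ at a large fixed height, and apply the Sobolev bound
$$\|\nabla\Delta^{-1}w\|_2^2\lesssim\|w\|_1^{1+\nu}\|w\|_\infty^{1-\nu}$$
to both parts. The upper part is small in $L^1$, so $\|\nabla\Delta^{-1}w\|_2^2=o(t^{2\nu-2})$.

A ball of mass $M$, radius $a$ and constant density $\varrho$ has $U=\varrho Ma^2/(d^2-4)$. Distinct balls have bounded interaction energy. Since $K-U$ is constant and $\bar\rho=2(d-2)/d$, we obtain (1.7).

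**Proof of (2).** Use Proposition 2.2 with type B, and write $y=t^\mu z$. Uniformly for bounded $z$, we have $\sigma\to\bar\rho$ and, by (1.5),
$$t^{-\beta}X\to(1+|z|^n)^\nu z,\qquad t^{-2}J\to(1+|z|^n)\big(1+(1+n\nu)|z|^n\big).$$
This gives locally uniform convergence to $P_n$.

Everywhere we have $\sigma/J\lesssim\theta^{-2}$ and $t+|X|^{1/\beta}\lesssim\theta$. This proves the pointwise bound, which in turn makes the convergence uniform. ∎

## 6 Thin shells and proof of Theorem 1.4

From now on time runs towards the singularity. Write $\varepsilon=\varepsilon_d$, and let $\langle\cdot\rangle$ denote the average over particles with respect to $f_0/(d\omega)$. The radius $r=|x|$ of a particle obeys
$$\ddot r=Lr^{-3}-m\,r^{1-d}.$$
Here $L\lesssim\varepsilon^2$ is its conserved squared angular momentum, and $m$ is the fraction of the mass inside radius $r$. The distribution of $r$ has no atoms, so $\langle m\rangle=\frac12$.

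Put $R=\langle r\rangle$, $g=R^{1-d}$ and $\lambda=R^{(d-4)/3}$. We make the bootstrap assumption
$$R\le2,\qquad|r-R|\le\varepsilon^{1/4}\lambda^{1/2}R\quad\text{for all particles}. \tag{6.1}$$

**Mean motion.** Under (6.1),
$$\ddot r=-g\big(m+O(|r-R|/R+\varepsilon^2\lambda^3)\big),\qquad\ddot R=-g\big(\tfrac12+O(\varepsilon^{1/4}\lambda^{1/2})\big). \tag{6.2}$$
Since $|\dot R(0)|\le\varepsilon$, integration gives $R\le1+O(\varepsilon)$ and $\dot R^2\lesssim gR$. The time spent in $R\ge\frac12$ is $O(1)$, and afterwards $-\dot R\approx(gR)^{1/2}$.

Define a new time by $ds=g^{2/3}dt$, $s(0)=0$. For $R\le\frac12$ we have $-dR/R\approx\lambda^{1/2}ds$. Therefore
$$1+s\lesssim\lambda^{-1/2},\qquad\int\lambda^{3/4}ds\lesssim1. \tag{6.3}$$

**Relative motion.** Let primes denote $d/ds$, and set
$$Z=g^{1/3}(r-R),\qquad V=g^{-1/3}(\dot r-\dot R),\qquad a=\frac{g'}{3g},\qquad\Psi(s,z)=\tfrac12\langle|z-Z|\rangle .$$
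Then $(r-R)/R=\lambda Z$. The bounds on $\dot R$ and $\ddot R$ give $|a|\lesssim\lambda^{1/2}$ and $|a'|\lesssim\lambda$. Since $\partial_z\Psi(s,Z)=m-\frac12$, equation (6.2) becomes
$$Z'=V+aZ,\qquad V'=-aV-\partial_z\Psi+e,\qquad|e|\lesssim\lambda(|Z|+\langle|Z|\rangle)+\varepsilon^2\lambda^3 .$$

Define the particle energy and the mean energy
$$\mathcal H=\tfrac12V^2+aZV+\Psi(s,Z),\qquad\mathcal E=\langle\mathcal H-\tfrac12\Psi(s,Z)\rangle .$$
By the symmetry of the pair interaction, $\langle\Psi(s,Z)\rangle'=2\langle\partial_s\Psi(s,Z)\rangle$. Hence
$$\mathcal H'=eZ'+a'ZV+\partial_s\Psi,\qquad\mathcal E'=\langle eZ'+a'ZV\rangle. \tag{6.4}$$

Since $\langle Z\rangle=0$, we have $\Psi(s,z)\approx|z|+\langle|Z|\rangle$. Assumption (6.1) says that $\lambda|Z|\le\varepsilon^{1/4}\lambda^{1/2}$. It implies $|aZ|\lesssim\varepsilon^{1/8}|Z|^{1/2}$ and $\lambda|Z|\lesssim\lambda^{3/4}|Z|^{1/2}$. Consequently,
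$$\mathcal H\approx V^2+|Z|+\langle|Z|\rangle,\qquad\mathcal E\approx\langle\mathcal H\rangle,\qquad|Z'|\lesssim\mathcal H^{1/2},$$
$$|eZ'+a'ZV|\lesssim\lambda^{3/4}(\mathcal H+\varepsilon^4).$$

Initially $\mathcal H\lesssim\varepsilon$. By (6.3), (6.4) and Gronwall's inequality, $\mathcal E\lesssim\varepsilon$ at all times. It follows that $|\partial_s\Psi|\le\frac12\langle|Z'|\rangle\lesssim\varepsilon^{1/2}$. A second application of Gronwall's inequality gives, for every particle,
$$\mathcal H\lesssim\varepsilon^{1/2}(1+s)\lesssim\varepsilon^{1/2}\lambda^{-1/2}.$$
Thus $|r-R|\lesssim\varepsilon^{1/2}\lambda^{1/2}R$, which improves (6.1) for small $\varepsilon$.

**Conclusion.** While $R$ is bounded below, the force on the particles is bounded, so the solution continues. By (6.2), $R$ reaches $0$ at a finite time $T$, and $r/R\to1$ uniformly. Integrating (6.2) gives
$$\dot R^2=(1+o(1))\frac{R^{2-d}}{d-2}.$$
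One more integration gives the stated law. ∎

## 7 Virial estimates and proof of Theorem 1.5

Let $M$ be the total mass. Call $m>0$ *admissible* if, for some $r_0>0$, the mass in $B_{r_0}$ is at most $m$ for all $t$ near $T$. In particular, $M$ is admissible. For admissible $m$ put
$$D(\tau)=\int_{T-\tau}^T(T-s)K(s)\,ds,\qquad B(\tau)=m^{1+2/d}\tau^{4/d}.$$
Constants in this section depend only on $d$.

**Lemma 7.1.** *For small $\tau$, $D(\tau)\lesssim B(\tau)$ and $\int_{T-\tau}^TK^{1/2}ds\lesssim B(\tau)^{1/2}$.*

*Proof.* Let $\psi(r)$ be a nonincreasing cutoff, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Let $w_R$ be the radial function supported in $B_{2R}$ with $w_R'=r\psi(r/R)$. Then $\nabla^2w_R\le\mathrm{Id}$.

Set $I=\int w_R\rho\,dx$. For $2R\le r_0$,
$$|I|\lesssim mR^2,\qquad|\dot I|\lesssim R(mK)^{1/2}.$$
The identity $\int\rho\,x\cdot\nabla\Phi=(d-2)U$ gives
$$\ddot I=\iint v\cdot\nabla^2w_R\,v\,f-\int\rho\,\nabla w_R\cdot\nabla\Phi\le2K-(d-2)U+\int_{|x|>R}\rho\,|x||\nabla\Phi| .$$
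By Newton's theorem, the last integral is $\lesssim m^2R^{2-d}+M^2r_0^{2-d}$. Since $K-U$ is constant, for small $R$ we obtain
$$\ddot I\le-(d-4)K+Cm^2R^{2-d}.$$

Take $R=(m\tau^2)^{1/d}$. Integrate twice from $T-\tau$ to $t'<T$, and let $t'\to T$. As $D'(\tau)=\tau K(T-\tau)$, we find
$$D\le CB+C(B\tau D')^{1/2}.$$
If $D(\tau)\le2CB(2\tau)$, the first claim holds. Otherwise, by monotonicity,
$$D(\tau')^2\le4C^2B(2\tau)\,\tau'D'(\tau')\quad\text{for }\tau'\in[\tau,2\tau].$$
Integrating $D'/D^2$ over this interval again gives $D(\tau)\lesssim B(\tau)$.

By Cauchy–Schwarz, $\int_{T-\tau}^{T-\tau/2}K^{1/2}ds\lesssim D(\tau)^{1/2}$. Summing over dyadic intervals proves the second claim. ∎

*Proof of Theorem 1.5.* For a Lipschitz function $\phi$,
$$\Big|\frac d{dt}\int\phi\rho\,dx\Big|\le\|\nabla\phi\|_\infty(2MK)^{1/2}.$$
Lemma 7.1 with $m=M$ therefore shows that $\rho(t)$ has a weak limit $\rho_T$. Every $m>M_0$ is then admissible. Letting $m\downarrow M_0$ gives the upper bound.

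For the lower bound we may assume $M_0>0$, and we take $m=2M_0$. The quantity $(\int\psi(|x|/R)^2\rho\,dx)^{1/2}$ has time derivative $O(K^{1/2}/R)$, and its limit at $T$ is at least $M_0^{1/2}$. Take $R=C'(M_0\tau^2)^{1/d}$ with $C'$ large. By Lemma 7.1, the mass in $B_{2R}$ at time $T-\tau$ is at least $M_0/4$. Hence
$$U\gtrsim M_0^2R^{2-d}\gtrsim M_0^{1+2/d}\tau^{-2+4/d}.$$
Conservation of energy gives the lower bound on $K$. ∎

## References

[1] J. Ben-Artzi, S. Calogero, S. Pankavich, Arbitrarily large solutions of the Vlasov–Poisson system, arXiv:1708.02307.

[2] Y.-P. Choi, I.-J. Jeong, Well-posedness and singularity formation for Vlasov–Riesz system, arXiv:2201.12988.

[3] Y. Guo, M. Hadžić, J. Jang, Continued gravitational collapse for Newtonian stars, *Arch. Ration. Mech. Anal.* 239 (2021).

[4] E. Horst, On the classical solutions of the initial value problem for the unmodified non-linear Vlasov equation I, II, *Math. Methods Appl. Sci.* 3 (1981) and 4 (1982).

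[5] E. Katriadakis, Global well-posedness for the four-dimensional repulsive Vlasov–Poisson system and for Vlasov–Riesz equations, arXiv:2609.09512.

[6] M. Lemou, F. Méhats, P. Raphaël, The orbital stability of the ground states and the singularity formation for the gravitational Vlasov Poisson system, *Arch. Ration. Mech. Anal.* 189 (2008).

[7] M. Lemou, F. Méhats, P. Raphaël, Uniqueness of the critical mass blow up solution for the four dimensional gravitational Vlasov–Poisson system, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 24 (2007).

[8] M. Lemou, F. Méhats, P. Raphaël, Stable self-similar blow up dynamics for the three dimensional relativistic gravitational Vlasov–Poisson system, *J. Amer. Math. Soc.* 21 (2008).

[9] M. Lemou, F. Méhats, C. Rigault, Stable ground states and self-similar blow-up solutions for the gravitational Vlasov–Manev system, arXiv:1006.0070.

[10] P.-L. Lions, B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov–Poisson system, *Invent. Math.* 105 (1991).

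[11] G. Loeper, Uniqueness of the solution to the Vlasov–Poisson system with bounded density, *J. Math. Pures Appl.* 86 (2006).

[12] F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schrödinger equation with critical nonlinearity, *Comm. Math. Phys.* 129 (1990).

[13] F. Merle, P. Raphaël, J. Szeftel, On collapsing ring blow-up solutions to the mass supercritical nonlinear Schrödinger equation, *Duke Math. J.* 163 (2014).

[14] M. V. Penston, Dynamics of self-gravitating gaseous spheres III, *Mon. Not. R. Astron. Soc.* 144 (1969).

[15] K. Pfaffelmoser, Global classical solutions of the Vlasov–Poisson system in three dimensions for general initial data, *J. Differential Equations* 95 (1992).

[16] G. Rein, L. Taegert, Gravitational collapse and the Vlasov–Poisson system, arXiv:1509.09154.
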